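\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{conj}{Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newenvironment{cproof}{\begin{proof}\renewcommand\qedsymbol{$\diamond$}}{\end{proof}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PD}{\mathtt{PD}}
\newcommand{\FP}{\mathtt{FP}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vN}{\mathcal N}
\newcommand{\M}{\mathcal M}

\title[Locally indicable $\PD_3$ groups]{Locally indicable Poincar\'e duality groups of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wall asked whether every Poincar\'e duality group of dimension three is the fundamental group of a closed $3$-manifold. We prove that such a group is a $3$-manifold group if and only if it is virtually locally indicable. We also answer the question for linear groups and for left-orderable groups, provided that they virtually split.

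These results follow from two others. Linear and left-orderable Poincar\'e duality groups of dimension three are almost coherent, and an almost coherent one that splits is a $3$-manifold group. A relative version gives an algebraic characterisation of classical knot groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wall's conjecture}
A group $G$ is a {\bf $\PD_n$ group} if it is of type $\FP$ over $\Z$ and $H^*(G;\Z G)$ is infinite cyclic and concentrated in degree $n$. Finite presentability is not assumed. The model examples are the fundamental groups of closed aspherical $n$-manifolds. For $n=2$ there are no others, by Eckmann, M\"uller and Linnell \cite{EM80,EL83}. For $n\geq4$ there are others \cite{Dav98}, and a finitely presented one in dimension four was announced recently \cite{OAI26}. The remaining case is surveyed in \cite{Wall04,Hil20}.

\begin{conj}[Wall]\label{wall}
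Every $\PD_3$ group is the fundamental group of a closed aspherical $3$-manifold.
\end{conj}

The conjecture is known for groups with an infinite cyclic normal subgroup \cite{Bow04}, for groups that map onto $\Z$ with finitely generated kernel \cite{HK07}, and for cubulated hyperbolic groups \cite{Mar13,Hai15}. Kielak's fibring theorem \cite{Kie20} reduces the case of $L^2$-acyclic virtually RFRS groups to the second of these. The required acyclicity was recently proved for finite aspherical Poincar\'e complexes whose groups virtually embed in right-angled Artin groups \cite{SVG26}.

Our criterion involves neither hyperbolicity nor a fibration. A group is {\bf locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. All RFRS groups have this property.

\begin{thmA}\label{A}
A $\PD_3$ group is the fundamental group of a closed aspherical $3$-manifold if and only if it is virtually locally indicable.
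\end{thmA}

Necessity is well known. A closed aspherical $3$-manifold has a finite cover with positive first Betti number, by geometrisation and \cite{Ago13}, and the group of an orientable such cover is locally indicable \cite{BRW05}.

We say that a group {\bf splits} if it acts on a tree without inversions and without a fixed vertex. For instance, a group that maps onto $\Z$ splits.

\begin{thmA}\label{B}
Let $G$ be a $\PD_3$ group with a finite-index subgroup that splits. Assume that either
\begin{enumerate}
\item $G$ is virtually residually $p$ for some prime $p$; or
\item $G$ is virtually left-orderable.
\end{enumerate}
Then $G$ is the fundamental group of a closed aspherical $3$-manifold.
\end{thmA}

Finitely generated linear groups satisfy (1) by \cite{Pla68}. So Conjecture \ref{wall} holds for all linear groups with positive virtual first Betti number.

\subsection{Coherence}
A group is {\bf almost coherent} if its finitely generated subgroups are of type $\FP_2$ over $\Z$. Scott's core theorem gives this for $3$-manifold groups. It is a frequent extra hypothesis in work on $\PD_3$ groups, and we can verify it in the cases above.

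\begin{thmA}\label{C}
A $\PD_3$ group that is virtually residually $p$ or virtually left-orderable is almost coherent.
\end{thmA}

The plan of attacking Conjecture \ref{wall} with Haken hierarchies goes back to Thomas \cite{Tho84}. Kapovich and Kleiner \cite{KK05} found surface groups inside every one-ended $\FP_2$ subgroup of infinite index. These correspond to immersed surfaces, whereas a hierarchy needs embedded ones. We construct the latter in Theorem \ref{surface} and deduce the following.

\begin{thmA}\label{D}
Let $G$ be an almost coherent $\PD_3$ group with a finite-index subgroup that splits. Then $G$ is the fundamental group of a closed aspherical $3$-manifold.
\end{thmA}

Locally indicable groups are left-orderable \cite{BH72}, so Theorems \ref{A} and \ref{B} follow from Theorems \ref{C} and \ref{D}. We do not prove Conjecture \ref{wall} in full. What remains is to show that every $\PD_3$ group is almost coherent and virtually splits.

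\subsection{Pairs and knot groups}
In the presence of a boundary, no splitting has to be assumed.

\begin{thmA}\label{E}
Let $A$ be the group of an orientable $\PD_3$ pair with non-empty boundary. If $A$ is virtually residually $p$ or virtually left-orderable, then the pair is that of a compact orientable $3$-manifold with incompressible boundary.
\end{thmA}

Consequently, a non-cyclic group is the group of a knot in $S^3$ if and only if it is locally indicable, forms an orientable $\PD_3$ pair with a single subgroup $\Z^2$, and is normally generated by an element of that subgroup. Indeed, this element generates the infinite cyclic abelianisation, so it is primitive in $\Z^2$. Dehn filling along it gives $S^3$, by the Poincar\'e conjecture.

\subsection{How the proofs go}
Following Jaikin-Zapirain and Morales \cite{JM23}, we recognise surface groups through their dualising modules. They study $H^2(G;\F_pG)$ through a module of projective dimension one, which they control by an $L^2$-dimension count together with a completion. We use similar tools on the subgroups of a $\PD_3$ group.

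{\bf Obtaining coherence:} The relation module of a finitely generated subgroup $C$ of infinite index is projective, and duality bounds its $L^2$-dimension. An ordering, or the pro-$p$ completion, then shows that it is finitely generated. Arguments of this kind also appear in \cite{KLL09,JL25}. Once $C$ is of type $\FP$, the module $H^2(C;\Z C)$ records the complementary regions of $C$. If $C$ is one-ended, their stabilisers are surface groups.

{\bf Finding embedded surfaces:} We want a splitting in which some half-space has only one such region. The inclusions of half-spaces induce maps between their sets of regions, and long composites of these maps are constant. We shorten the longest non-constant composites by unfolding the tree. This is modelled on Waldhausen's treatment of nilpotent objects \cite{Wal78}. The unfolding may create infinitely generated stabilisers. Proposition \ref{chambers}, which again rests on projectivity of the relation module, replaces them with finitely generated free factors.

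{\bf Building the manifold:} We cut along a maximal family of closed surfaces. Reflecting a piece in its boundary and unfolding again gives a surface with boundary. Its complement turns out to consist of compression bodies.

\section{Preliminaries}

A {\bf surface group} is the fundamental group of a closed surface with $\chi\leq0$. Its subgroups of infinite index are free.

Finitely generated groups carry left-invariant word metrics. We say that a set $A$ is {\bf near} a set $B$, and write $A\preceq B$, if $A\subseteq N_r(B)$ for some $r$. We write $A\simeq B$ if each is near the other. A set near two subgroups is near their intersection, and a subgroup near another one is virtually contained in it. The set of edges joining $A$ to its complement $A^c$ is denoted by $\delta A$.

\subsection{Duality groups and pairs}
Subgroups of infinite index in a $\PD_3$ group have cohomological dimension at most two \cite{Str77}. So they are of type $\FP$ as soon as they are of type $\FP_2$.

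Let $\Om$ be a non-empty $A$-set with finitely many orbits. By \cite[Sections 4, 6 and 8]{BE78}, $(A,\Om)$ is an orientable $\PD_3$ pair if and only if $A$ is of type $\FP$ and $H^*(A;\Z A)$ is concentrated in degree two, where it is isomorphic to $\ker(\Z\Om\to\Z)$. The pair then satisfies Lefschetz duality, and its double is an orientable $\PD_3$ group. The stabilisers of the points of $\Om$ are orientable $\PD_2$ groups, and hence surface groups.

\subsection{Deep components}
From now on, $\Ga$ is a group with a normal subgroup $G$ of finite index that is an orientable $\PD_3$ group. Let $X$ be a Cayley graph of $\Ga$, with finitely many orbits of $2$-cells attached so that $H_1(X)=0$. For $C\leq\Ga$, a component of $X\setminus N_r(C)$ is {\bf deep} if it is not near $C$. The next result is due to Kapovich and Kleiner \cite{KK05}. We include a short proof.

\begin{pro}\label{core}
Let $C\leq G$ be an infinite subgroup of infinite index and of type $\FP_2$. Let $\Om_r$ be the set of deep components of $X\setminus N_r(C)$. Then $\Om_{r+1}\to\Om_r$ is bijective for large $r$. If $\Om(C)$ denotes the resulting $C$-set, then
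\[H^2(C;\Z C)\cong\ker(\Z\Om(C)\to\Z).\]
In particular, if $C$ is one-ended then $(C,\Om(C))$ is an orientable $\PD_3$ pair.
\end{pro}

\begin{proof}
Let $X_r$ be the full subcomplex on the vertices outside $N_r(C)$. It has finitely many $C$-orbits of components, so the union of those that are not deep is near $C$. Hence $\Om_{r+1}\to\Om_r$ is onto.

Shapiro's lemma and duality give $H^2(C;\Z C)\cong H_1(G;\operatorname{Coind}_C^G\Z C)$. This is the first homology of the complex $\varprojlim C_*(X,X_r)$, so there is an exact sequence
\[0\to\varprojlim\nolimits^1H_2(X,X_r)\to H^2(C;\Z C)\to\varprojlim\ker(\Z\Om_r\to\Z)\to0.\]
The middle term is countable because $C$ is of type $\FP$. The $\varprojlim^1$ of a sequence of countable groups is zero or uncountable \cite{Gra66}, so it is zero. A sequence of surjections with countable inverse limit is eventually bijective.
\end{proof}

\begin{cor}\label{indicable}
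Every non-trivial subgroup of $G$ of infinite index and of type $\FP_2$ maps onto $\Z$.
\end{cor}

\begin{proof}
By Grushko's theorem we may assume that the subgroup is one-ended. Its Euler characteristic is then half that of its boundary surfaces, and so is at most zero. As its cohomological dimension is two, its first Betti number is positive.
\end{proof}

\subsection{Half-spaces}
Assume that $\Ga$ is almost coherent. A {\bf half-space} is a set $A\subset\Ga$, preserved by a finitely generated subgroup $C$ that has finitely many orbits on $\delta A$, such that neither $A$ nor $A^c$ is near $C$. We call $C$ a {\bf group of $A$}. It is infinite, of infinite index, and determined up to commensurability. We call $A$ {\bf planar} if $C$ is virtually a surface group.

Put $A_r=\{x:d(x,A^c)>r\}$. By Proposition \ref{core}, the set of deep components of $A_r$ is independent of $r$ for large $r$. We fix such an $r$, call these sets the {\bf components} of $A$, and denote the set of them by $\Om(A)$.

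\begin{lem}\label{half}
Let $A$ and $B$ be half-spaces.
\begin{enumerate}
\item We have $A\preceq B$ if and only if $B^c\preceq A^c$.
\item If $A\preceq B$, then each component of $A$ is near exactly one component of $B$. This defines a map $\Om(A)\to\Om(B)$, compatible with composition, and $A$ is near the union of the components in its image.
\item If $A$ has a one-ended group, then its components are planar half-spaces, and $N_r(A)$ is connected and one-ended for large $r$.
\item If $B$ is planar, then $B$ and $B^c$ have one component each. If in addition $\delta A\preceq B^c$, then $B\preceq A$ or $B\preceq A^c$.
\end{enumerate}
\end{lem}

\begin{proof}
By cocompactness, $A$ is near the union of the deep components of $A_s$, for every $s$. In particular, a set near $\delta A$ cannot contain arbitrarily large balls.

If $A\subseteq N_r(B)$, then $B^c\preceq(B^c)_r\subseteq A^c$. This proves (1). It follows that, for each $r$, we have $A_s\subseteq B_r$ when $s$ is large. This gives the map in (2). It is unique because a set near two components of $B$ is near $\delta B$.

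The first assertions of (3) and (4) follow from Proposition \ref{core}. For large $r$ we have $N_r(A)=A\cup W$, where $W$ is a connected neighbourhood of $\delta A$ that is near $C$. Given a finite cut of $N_r(A)$, one side contains almost all of $W$. The other side has finite coboundary in $X$, and so is finite. This proves (3). Finally, if $\delta A\preceq B^c$, then the deep component of $B_s$ misses $\delta A$ for large $s$.
\end{proof}

Two half-spaces are {\bf nested} if a side of one is near a side of the other. Otherwise they {\bf cross}. By Lemma \ref{half}, two planar half-spaces are nested if and only if the coboundary of one is near a side of the other. They are also nested if their coboundaries are near opposite sides of a third planar half-space.

\subsection{Splittings}
Let $T$ be a $\Ga$-tree with base vertex $v_0$. An oriented edge $e$ determines the set of all $g\in\Ga$ such that $gv_0$ lies on the head side of $e$. Changing $v_0$ changes this by a set near $\Ga_e$. It is a half-space if $T$ is minimal and $\Ga_e$ is finitely generated.

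For a finitely generated $H\leq\Ga$, let $T_H$ be its minimal subtree. This has no edges when $H$ is elliptic. An edge lies in $T_H$ if and only if $H$ is near neither of its two sides.

We use three known results. The first is proved with Dunwoody's tracks.

\begin{thm}\label{known}
Let $H$ be a finitely generated group.
\begin{enumerate}
\item \cite[Chapter VI]{DD89} If $H$ is of type $\FP_2$ and splits, then it splits over finitely generated subgroups of the edge groups.
\item \cite{MS25} If $H$ is one-ended and splits over finitely generated accessible subgroups, then it has a minimal splitting, over finitely generated subgroups of these, all of whose half-spaces are one-ended.
\item \cite[Theorem 2.8]{SS00} If a half-space $A$ with group $C$ is nested with all its translates, then $H$ has a one-edge splitting over a group commensurable with $C$, with a half-space $A'\simeq A$.
\end{enumerate}
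\end{thm}

\subsection{Chambers in two-dimensional groups}

\begin{pro}\label{chambers}
Let $C$ be a group of type $\FP$ and of cohomological dimension at most two. Let $\{Z_i\}$ be subsets of $C$, indexed equivariantly by a $C$-set whose stabilisers are free or surface groups. Suppose that each edge of a Cayley graph lies in $\delta Z_i$ for only finitely many $i$. Let $K$ be the subgroup of elements that no $Z_i$ separates from $1$. Then every finitely generated $K_0\leq K$ lies in a finitely generated free factor of $K$.
\end{pro}

\begin{proof}
Discard the sets with empty coboundary and add all complements. There are finitely many orbits of indices $i$, and the stabiliser of $i$ has finitely many orbits on $\delta Z_i$.

Let $Y$ be the Cayley graph with finitely many orbits of $2$-cells attached so that $H_1(Y)=0$. The module $P$ of $1$-cycles is projective, so $\partial\colon C_2(Y)\to P$ has a section $\sigma$. For a $2$-cell $x$, let $\sigma_x\colon P\to\Z$ be the coefficient of $x$ in $\sigma$. Call $x$ {\bf $r$-removable from} a set $W$ if $\sigma_x$ extends to a $1$-cochain that vanishes on $N_r(W)$ and has finite support in each $N_s(W)$.

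\emph{Step 1. For each $r$ there is $r'$ such that, for all $i$, every $2$-cell outside $N_{r'}(Z_i)$ is $r$-removable from $Z_i$.}

It suffices to treat one index $i$, with stabiliser $L$. As a $\Z L$-module, the augmentation ideal $I_C$ is the sum of $I_L$ and a free module. So it has a presentation with finitely many relations. Comparing this with $C_1(Y)/P\cong I_C$ gives a $\Z L$-map $t\colon C_1(Y)\to P$ such that $(1-t)P$ lies in a finitely generated submodule of $P$.

Put $b=\sigma_xt$. By equivariance, $b$ has finite support in each $N_s(L)$. If $x$ is far enough from $L$, then $b$ extends $\sigma_x$ and vanishes on any prescribed neighbourhood of $\delta Z_i$. The coboundary of $b$ is then $\sigma_x\partial$, which is supported at bounded distance from $x$. So if $x$ is far from $Z_i$, setting $b$ equal to zero on $Z_i$ does not change its coboundary. The resulting cochain still extends $\sigma_x$.

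\emph{Step 2. For each $r$, all but finitely many $K$-orbits of $2$-cells are $r$-removable from $K$.}

Every $Z_i$ that contains $1$ contains $K$. By Step 1, it is enough to consider the vertices $y$ that lie within a fixed distance of all such $Z_i$. For such a $y$, every set separating $y^{-1}$ from $1$ has a coboundary edge in a fixed ball about $1$. So there are finitely many possibilities for the collection of these sets. If $y_1$ and $y_2$ give the same collection, then nothing separates $y_1^{-1}$ from $y_2^{-1}$, and so $y_2y_1^{-1}\in K$.

\emph{Step 3. The free factor.}

By Step 2 we can choose cochains $b_x$, equivariantly under $K$, for all but finitely many orbits of $x$, with the corresponding values of $r$ tending to infinity. Then $\beta(e)=\sum_xb_x(e)x$ is a finite sum and defines a $\Z K$-map $\beta\colon C_1(Y)\to C_2(Y)$. On $P$ it agrees with $\sigma$ outside finitely many orbits of cells. Hence $(1-\partial\beta)P\subseteq C_1(N_s(K))$ for some $s$.

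For $k\in K$, let $\gamma_k$ be a path from $1$ to $k$. The formula $d(k)=(1-\partial\beta)\gamma_k$ defines a derivation from $K$ to the free $\Z K$-module $C_1(Y)/C_1(N_s(K))$. After increasing $s$, it vanishes on $K_0$. If $d(k)=0$, then $k-1$ bounds a chain in $N_s(K)$. So $k$ lies in the stabiliser $K_1\leq K$ of the component of $N_s(K)$ containing $1$, which is finitely generated.

By the Almost Stability Theorem \cite[Theorem III.8.5]{DD89}, the kernel of a derivation into a free module is a vertex stabiliser of a tree with finite edge stabilisers. As $K$ is torsion-free, $\ker d$ is a free factor. It is a retract of $K_1$, and so it is finitely generated.
\end{proof}

\section{The proof of Theorem \ref{C}}

The hypothesis is needed only for the subgroup. Since type $\FP_2$ passes to finite extensions, Theorem \ref{C} follows from the next statement.

\begin{thm}\label{coherent}
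Let $C$ be a finitely generated subgroup of infinite index in an orientable $\PD_3$ group $G$. If $C$ is residually $p$ or left-orderable, then $C$ is of type $\FP$.
\end{thm}

\begin{proof}
We may assume that $C\neq1$. Let $P\subseteq(\Z C)^n$ be the relation module of a finite generating set. It is projective. Let $\vN$ be the von Neumann algebra of $C$, with the dimension function of \cite[Chapter 6]{Luc02}.

\begin{claim}\label{finitedim}
The module $\vN\otimes_{\Z C}P$ has finite dimension.
\end{claim}

\begin{cproof}
The kernel of $\vN\otimes P\to\vN^n$ is $H_2(C;\vN)\cong H^1(G;\operatorname{Ind}_C^G\vN)$. Let $Q$ be the quotient of $\operatorname{Coind}_C^G\vN$ by $\operatorname{Ind}_C^G\vN$. There is an exact sequence
\[Q^G\to H^1(G;\operatorname{Ind}_C^G\vN)\to H^1(C;\vN),\]
whose last term has dimension at most $n$. So it suffices to show that $Q^G=0$.

An element of $Q^G$ is represented by a $C$-equivariant function $f\colon G\to\vN$ that is constant on the components of some $X\setminus N_r(C)$. If a component has infinite stabiliser, then $f$ vanishes on it, because an infinite subgroup fixes no non-zero element of $\vN$. If it has trivial stabiliser, then its coboundary is finite, and so it is finite because $G$ is one-ended. There are finitely many orbits of components. Hence $f$ is supported near $C$ and represents zero.
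\end{cproof}

Choose a dual basis, so that $x=\sum_if_i(x)e_i$ for all $x\in P$. Almost all $f_i$ vanish on any given finitely generated submodule. It is therefore enough to find a finitely generated $P_0\leq P$ such that every $f\colon P\to\Z C$ vanishing on $P_0$ is zero.

Suppose that $C$ is left-orderable. By Claim \ref{finitedim} we can choose $P_0$ so that $\vN\otimes(P/P_0)$ has dimension less than one. Every non-zero element of $\Z C$ generates a submodule of $\vN$ of dimension one \cite{Lin92}. So $f=0$.

Suppose that $C$ is residually $p$, and let $I$ be the augmentation ideal. If the free abelian group $P/IP$ has rank at least $k$, then there are maps $(\Z C)^k\to P\to(\Z C)^k$ whose composite is the identity modulo $I$. For every finite $p$-quotient $\bar C$, this composite is invertible over $\F_p\bar C$, and hence over $\Q\bar C$. By L\"uck approximation \cite[Chapter 13]{Luc02} it has rank $k$ over $\vN$. So Claim \ref{finitedim} shows that $P/IP$ is finitely generated. Choose $P_0$ with $P=P_0+IP$. Then $f(P)=If(P)$, so $f(P)\subseteq\bigcap_mI^m$. This intersection is zero, since $I$ has nilpotent image in each ring $(\Z/p^j)\bar C$.
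\end{proof}

\section{Splitting over surface groups}

The main step towards Theorem \ref{D} is the following. Torsion is allowed because we shall apply it to reflection groups.

\begin{thm}\label{surface}
Let $\Ga$ be an almost coherent virtual $\PD_3$ group with a splitting $T_0$. Then $\Ga$ has a one-edge splitting whose edge group is virtually a surface group and is virtually contained in an edge group of $T_0$.
\end{thm}

\begin{proof}
Call a splitting {\bf admissible} if it has one orbit of edges, and its edge groups are finitely generated, one-ended and contained in edge groups of $T_0$.

\begin{claim}
There is an admissible splitting.
\end{claim}

\begin{cproof}
Finitely generated virtually torsion-free groups are accessible. Apply parts (1) and (2) of Theorem \ref{known}, and collapse all but one orbit of edges. Let $A$ be a half-space of the result.

An almost invariant subset of the edge group determines a subset $D\subseteq\delta A$ such that the restriction $u$ of the cocycle $d1_A$ to $D$ has finitely supported coboundary. Since $H^2(\Ga;\Z\Ga)=0$, the cochain $u$ agrees with some $df$ outside a finite set. As $A$ and $A^c$ are one-ended, $f$ is almost constant on each of them. So $D$ is finite or cofinite in $\delta A$, and the edge group is one-ended.
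\end{cproof}

Let $T$ be admissible. We use the same letter for an oriented edge and its half-space. We write $h<h'$ if the head side of $h$ in $T$ is properly contained in that of $h'$. We use one radius to define all components, so that the maps $\Om(h)\to\Om(h')$ are given by inclusion.

A chain $h_1<\dots<h_m$, with $m\geq1$, is {\bf active} if $\Om(h_1)\to\Om(h_m)$ is not constant. The distance from $h_1$ to $h_m^c$ grows linearly with $m$, and a fixed neighbourhood of $h_1$ is connected. So active chains have bounded length. Let $n$ be their maximal length. If there are none, the half-spaces are planar and we are done.

Call one of the two orbits of oriented edges {\bf positive}, and let $h$ be positive. Put two components of $h$ in the same {\bf class} if they have the same image in $\Om(h_n)$ for every chain $h=h_1<\dots<h_n$. For $\om\in\Om(h)$, let $S_\om$ be its stabiliser in $C=G\cap\Ga_h$. This is a surface group.

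\begin{claim}
Let $K\leq C$ be the stabiliser of the class of $\om$. Then $S_\om$ lies in a unique finitely generated one-ended free factor $K_\om$ of $K$.
\end{claim}

\begin{cproof}
Fix $x\in\om$. For every $h_n$ as above and every $\eta\in\Om(h_n)$, consider the set $\{c\in C:cx\in\eta\}$. Each edge of $X$ lies in $\delta\eta$ for only finitely many pairs $(h_n,\eta)$. The stabiliser of such a pair is a subgroup of a surface group. The elements that these sets do not separate from $1$ are exactly those of $K$.

By Proposition \ref{chambers}, $S_\om$ lies in a finitely generated free factor of $K$, and hence in one of its one-ended Grushko factors. Two one-ended free factors are equal or intersect trivially.
\end{cproof}

A {\bf part} of $h$ is the union $U$ of all the components $\om$ in a given class for which $K_\om$ is a given subgroup. It is a half-space with one-ended group $K_\om$, and $\Om(U)$ is a subset of $\Om(h)$. We regard a part as labelled by its edge $h$. The group $\Ga$ permutes the parts.

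\begin{claim}\label{compatible}
If $a<h$, then all components of $a$ lie in one part of $h$.
\end{claim}

\begin{cproof}
They lie in one class, by the maximality of $n$. Let $W$ be the union of this class and $K$ its stabiliser. Let $\om\subseteq W$ contain a component of $a$, and let $\tau$ be a $K$-tree with trivial edge stabilisers in which $K_\om$ is a vertex stabiliser. Choose $r$ and $s$ so that $N_r(a)$ is connected, one-ended and contained in $N_s(W)$.

Map $N_s(W)$ equivariantly to $\tau$, sending each component $\om'$ to the vertex fixed by $S_{\om'}$. Only finitely many $K$-orbits of edges are not collapsed, so each edge of $\tau$ determines a finite cut of $N_r(a)$. Hence all components of $a$ are sent to the same vertex.
\end{cproof}

\begin{claim}\label{turn}
If $U\neq U'$ are parts of $h$, then $\Om(U')\to\Om(U^c)$ is constant.
\end{claim}

\begin{cproof}
If they lie in different classes, then $U\subseteq\eta$ and $U'\subseteq\eta'$ for distinct components of some $h_n$. The map factors through $\Om(\eta')$, which is a point. If they lie in the same class, then their groups intersect trivially, so $N_r(U')\cap N_s(U)$ is finite for all $r$ and $s$. The claim follows because $N_r(U')$ is one-ended.
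\end{cproof}

\begin{claim}\label{single}
If some part consists of a single component $\om$, then the theorem holds.
\end{claim}

\begin{cproof}
Let $\om'\subseteq h'$ be a translate of $\om\subseteq h$. If $h'=h$, then the two are equal or disjoint. Otherwise Claim \ref{compatible} shows that a side of $h'$ is near a side of $\om$. So a side of $\om$ is near a side of $h'$. As $\om$ is planar, this side has only one component, and so it is near $\om'$ or near $\om'^c$. Now apply Theorem \ref{known}(3).
\end{cproof}

From now on we assume that no part is a single component. In particular $n\geq2$.

\begin{claim}\label{onto}
For every part $U$ of $h$, the map $\Om(h^c)\to\Om(U^c)$ is onto.
\end{claim}

\begin{cproof}
Suppose that $\xi$ is not in the image. Then $h^c\preceq\xi^c$, so $\xi\preceq\om$ for some $\om\in\Om(h)$. This $\om$ is not contained in $U$, so it is near a component of $U^c$, which must be $\xi$. Thus $\om\simeq\xi$ and $\delta\om\preceq\delta U$. It follows that $S_\om$ is virtually contained in the group of $U$. So $\om$ and $U$ lie in different classes.

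Hence $\om\subseteq\eta$ and $U\subseteq\eta^c$ for a component $\eta$ of some $h_n$. Then $\delta\om\preceq\eta^c$, and Lemma \ref{half}(4) gives $\eta\preceq\om$. Every component in the class of $\om$ lies in $\eta$, and therefore equals $\om$. This contradicts our assumption.
\end{cproof}

Let $U$ and $U'$ be distinct parts of positive edges $h$ and $h'$. Up to exchanging the two, one of the following holds.
\begin{enumerate}
\item[(i)] $h=h'$. Then $U\preceq U'^c$.
\item[(ii)] $h<h'^c$. Then $U\preceq U'^c$.
\item[(iii)] $h<h'$. Then $U\preceq V'$, where $V'$ is the part of $h'$ with $h\preceq V'$.
\item[(iv)] $h^c<h'$. Then $V^c\preceq V'$, where $V$ and $V'$ are the parts of $h$ and $h'$ with $h'^c\preceq V$ and $h^c\preceq V'$.
\end{enumerate}
For (iv), note that $V^c\preceq h'$. By Claim \ref{onto}, $\Om(V^c)$ and $\Om(h^c)$ have the same image in $\Om(h')$.

Call the relations in (i) {\bf turns}. Call those in (ii)--(iv), and those obtained from them by taking complements, {\bf straight}. Any two parts are nested, either by a straight relation or by a composite of relations that includes a turn.

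\begin{claim}
Each $\Ga$-orbit of parts is the set of positive edges of an admissible splitting $T'$. The order on $T'$ is given by the relations above, and the half-space of the edge $U$ is $\simeq U$.
\end{claim}

\begin{cproof}
For an edge $f$ on the head side of $h$, let $a_f<h$ be the side of $f$ that points away from $h$. For a part $U$ of $h$, let $\widehat U$ be the set of such $f$ with $a_f\preceq U$. By Claim \ref{compatible}, these sets partition the edges on the head side of $h$.

The relations (i)--(iii) clearly become inclusions between these sets and their complements. For (iv), let $f\notin\widehat V$. The edge $h'$, the edges beyond it and the edges between $h$ and $h'$ all lie in $\widehat V$. So $f$ is on the head side of $h'$, and its side pointing away from $h'$ is near $V^c$. Thus $f\in\widehat V'$. By looking at the edges $h$ and $h'$ themselves, one sees that all the inclusions are strict, except possibly the one in (iv).

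Fix an edge $e$ of $T$. Each $g\in\Ga$ is at uniformly bounded distance from a component of each side of $ge$. So $\{g:ge\in\widehat U\}$ differs from $U$ by a set near $\delta U$.

Given two edges, choose a finite connected subgraph of $X$ that meets a component of each of their four sides. If $\widehat U$ separates the two edges, then this subgraph meets $\delta U$. This happens for only finitely many $U$.

Hence the sets $\widehat U$ in one orbit, with their complements, are the oriented edges of a tree \cite[Section II.1]{DD89}. If equality occurs in (iv), subdivide every edge and let the positive edges point to the midpoints. The stabiliser of the edge $U$ lies in $\Ga_h$ and is a group of the half-space $U$. There is no fixed vertex, because neither side of $U$ is near $\delta U$.
\end{cproof}

For an oriented edge $B$ of $T'$, put $\overline B=h$ if $B$ is a part of $h$, and $\overline B=h^c$ if $B$ is the complement of one.

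\begin{claim}\label{shorter}
If $B_1<\dots<B_m$ is active in $T'$ and $m\geq2$, then $\overline B_1<\dots<\overline B_m$ is an active chain in $T$. If $B_1$ is positive, then $m<n$.
\end{claim}

\begin{cproof}
By Claim \ref{turn}, each relation $B_i<B_{i+1}$ is straight. So $\overline B_i<\overline B_{i+1}$. Consider the composite
\[\Om(B_1\cap\overline B_1)\to\Om(B_1)\to\Om(B_m)\to\Om(B_m\cup\overline B_m).\]
The first map is the identity or the surjection of Claim \ref{onto}. The last map is injective. So the composite is not constant. It also factors through $\Om(\overline B_1)\to\Om(\overline B_m)$, which proves the first assertion. If $B_1$ is a part, then two of its components have different images in $\Om(\overline B_m)$. They lie in one class, so $m\neq n$.
\end{cproof}

Thus active chains in $T'$ have length at most $n$, and none of length $n$ starts at a positive edge. If some of length $n$ remain, reverse the choice of positive edges and repeat the construction. By Claim \ref{shorter}, the resulting tree has no active chain of length $n$. Since $n$ cannot decrease forever, we eventually reach the situation of Claim \ref{single}.
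\end{proof}

\section{The proofs of Theorems \ref{D} and \ref{E}}

Let $(A,\Om)$ be an orientable $\PD_3$ pair. A {\bf closed splitting} of the pair is a one-edge splitting of $A$ over a surface group, in which all boundary subgroups are elliptic and none is commensurable with an edge group. We first treat the pairs that have none.

\begin{thm}\label{small}
Let $(A,\Om)$ be an orientable $\PD_3$ pair with no closed splitting, and suppose that $A$ is locally indicable. Then it is the pair of a compact orientable $3$-manifold with incompressible boundary.
\end{thm}

\begin{proof}
Let $S_i=\pi_1\Sigma_i$, for $1\leq i\leq m$, represent the boundary subgroups, and put $\Sigma=\bigsqcup\Sigma_i$. Define
\[\Ga=\langle A,r_1,\dots,r_m\mid r_i^2=[r_i,S_i]=1\rangle.\]
The kernel $G$ of the map $\Ga\to\Z/2$ that counts the letters $r_i$ is the double of the pair. The retraction $\Ga\to A$ that kills the $r_i$ is injective on the vertex groups of the double, so its kernel meets $G$ in a free group. Hence $G$ is locally indicable, and $\Ga$ is almost coherent by Theorem \ref{C}.

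The group $\Ga$ acts, with inversions, on a tree $\M$ with vertex set $\Ga/A$. Each edge is inverted by exactly one conjugate $r$ of some $r_i$, and we name the edge after it. Its pointwise stabiliser $S_r$ is centralised by $r$. The edges at the vertex $A$ form the $A$-set $\Om$. For $r\in\Om$, let $\mu_r$ be the side of $r$ that does not contain $A$. It is planar.

\begin{claim}\label{closed}
Let $\om$ be a planar half-space with group $S\leq A$ that is nested with all its translates. Then $S$ is commensurable with $S_r$ for some $r\in\Om$.
\end{claim}

\begin{cproof}
Take the splitting given by Theorem \ref{known}(3). Each coset $gS$ lies on one side of each edge of $\M$. So no $\mu_r$ crosses a translate of $\om$, and every $S_r$ is elliptic. If $g\notin A$, then an edge of $\M$ separates $gS$ from $A$, so $A$ is near one side of $g\om$. Hence the edges in the minimal subtree of $A$ correspond to $A$-translates of $\om$. If there are any, we obtain a closed splitting unless the claim holds.

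Otherwise $A$ is near one side of $\om$, say $\om^c$. Then the deep component of $\om_s$ is far from $A$ for large $s$, so it lies in one $\mu_r$. Now $S$ is near both $\mu_r$ and $A$, and so it is near $S_r$.
\end{cproof}

The kernel of $H_1(\Sigma;\Q)\to H_1(A;\Q)$ is isotropic. So there is a homomorphism $\phi\colon A\to\Z$ that is non-trivial on every $S_i$. Extend it to $\Ga$, and apply Theorem \ref{surface} to the resulting action on a line. We obtain a one-edge splitting $T$ whose edge groups $\Ga_e$ are virtually surface groups and lie in $\ker\phi$. They are therefore not commensurable with any $S_r$. By Claim \ref{closed}, the orientable surface group $G_e=G\cap\Ga_e$ is not elliptic in $\M$. Let $\M_e$ be its minimal subtree.

\begin{claim}\label{proper}
The tree $T_A$ has exactly one $A$-orbit of edges, with stabiliser $\pi_1F$ for a compact orientable surface $F$ with non-empty boundary. The trees $T_{S_i}$ are dual to a family $c$ of disjoint curves on $\Sigma$. The inclusions of edge groups identify the components of $c$ with those of $\partial F$.
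\end{claim}

\begin{cproof}
The conditions $e\subseteq T_{S_r}$ and $r\subseteq\M_e$ both say that the half-spaces of $e$ and $r$ cross. Suppose that they do. The involution $r$ centralises $S_r$, so it fixes every axis in $T_{S_r}$ pointwise. Thus $r\in\Ga_e$.

The group $\Ga_e$ acts properly and cocompactly on the hyperbolic or Euclidean plane \cite{Ker83}, and $G_e\cap S_r$ preserves the fixed set of $r$. This set is not the whole plane, because $G_e$ and $S_r$ are not commensurable. So $G_e\cap S_r$ is cyclic. It is non-trivial since $S_r$ is one-ended.

A minimal splitting of an orientable surface group over infinite cyclic groups is dual to a family of disjoint simple closed curves \cite[Theorem III.2.6]{MoS84}. This applies to $T_{S_i}$ and gives $c$. It also applies to $\M_e$. Choose $e$ so that $\M_e$ contains the vertex $A$. Then $G_e\cap A=\pi_1F$ for a compact surface $F$. Its boundary components correspond to the $\pi_1F$-orbits of those $r\in\Om$ that cross $e$.

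An edge $e'$ lies in $T_A$ if and only if $\M_{e'}$ contains the vertex $A$. Indeed, if it does, then $e'$ crosses some $r\in\Om$. If it does not, then $\Ga_{e'}$ is near some $\mu_r$, so $\mu_r^c$ is near one side of $e'$, and so is $A$.

The group $\Ga_e$ inverts every edge of $\M_e$, so it is transitive on the vertices of $\M_e$. Hence $A$ is transitive on the edges of $T_A$. The components of $c$ and those of $\partial F$ now both correspond to the $A$-orbits of crossing pairs $(e',r)$ with $r\in\Om$, and they carry the same cyclic groups.
\end{cproof}

\begin{claim}\label{factors}
The map $r\mapsto S_r$ is a bijection from the set of $r\in\Om$ with $S_r$ elliptic in $T$ to the set of one-ended free factors of vertex stabilisers of $T_A$.
\end{claim}

\begin{cproof}
First, suppose that $S_r$ and $S_{r'}$ are commensurable for distinct $r,r'\in\Om$. Then $\mu_{r'}\simeq\mu_r^c$, so $A$ is near $S_r$. As $A$ is not elliptic, neither is $S_r$.

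Let $P$ be a one-ended free factor of the stabiliser $B\leq A$ of a vertex $v$. Choose $r_0\in\Om$ with $S_{r_0}$ not elliptic. Let $\om\in\Om(P)$ be the deep component with $\mu_{r_0}\preceq\om$, and let $S\leq P$ be its stabiliser. We check that $\om$ and $g\om$ are nested for all $g\in\Ga$.
\begin{itemize}
\item If $g\notin A$, then $S$ and $gS$ lie on opposite sides of an edge of $\M$.
\item If $g\in A\setminus B$, then they are near opposite sides of an edge between $v$ and $gv$.
\item If $g\in B\setminus P$, then $S\cap gSg^{-1}=1$. So $gS$, being one-ended, is near one side of $\om$.
\item If $g\in P$, then $\om$ and $g\om$ are equal or disjoint.
\end{itemize}

By Claim \ref{closed}, $\om\simeq\mu_r$ or $\om\simeq\mu_r^c$ for some $r\in\Om$ with $S_r$ elliptic. The first case would force $r=r_0$. So $P\subseteq\om^c\cap A$ is near $S_r$, and the two groups are commensurable. As the edge groups of $T_A$ are free, $S_r$ fixes $v$ and lies in $P$. By the first paragraph, $P$ fixes $r$. Thus $P=S_r$.

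Conversely, every elliptic $S_r$ lies in a one-ended free factor of a vertex stabiliser. This factor is some $S_{r'}$, and the first paragraph gives $r=r'$.
\end{cproof}

We now build the manifold. Each vertex group $B$ of $A\backslash T_A$ is finitely generated. By Claim \ref{factors}, it has a classifying space $K_B$ consisting of a rose with $\ell$ petals, joined by arcs to $k$ of the surfaces $\Sigma_i$. Each elliptic $\Sigma_i$ occurs exactly once. Attach $F\times[-1,1]$ to obtain a classifying space $K$ for $A$.

By Claim \ref{proper}, the boundary is represented by a map $\Sigma\to K$ that is the identity on the elliptic components and is transverse to $F=F\times0$. The preimage of $F$ is $c$, and it maps homeomorphically onto $\partial F$. We treat maps as inclusions by using mapping cylinders.

Intersecting the fundamental class of $(K,\Sigma)$ with $F$ gives a class in $H_2(F,\partial F)$ whose boundary is a fundamental class of $c$. So it is a fundamental class of $F$. Cutting $\Sigma$ along $c$ and gluing in two copies of $F$ therefore gives closed oriented surfaces $\Sigma_B\to K_B$. Both $(K,\Sigma)$ and $(F,\partial F)$ satisfy Lefschetz duality over $\Q$. By the five lemma, so does each $(K_B,\Sigma_B)$.

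\begin{claim}\label{compression}
The map $\Sigma_B\to K_B$ extends over a compression body $M_B$ with boundary $\Sigma_B$, whose fundamental group is abstractly isomorphic to $B$.
\end{claim}

\begin{cproof}
The surface $\Sigma_B$ consists of the $k$ surfaces $\Sigma_i$, of genera $g_i$, and a non-empty remainder $\Sigma'$. By duality, $H_1(K_B,\Sigma_B;\Q)\cong H^2(B;\Q)$ has dimension $k$. So $\Sigma'$ is connected, and $H_1(\Sigma_B;\Q)\to H_1(B;\Q)$ is onto. The equation $\chi(\Sigma_B)=2\chi(B)$ shows that $\Sigma'$ has genus $\ell+\sum g_i$. Since $\Sigma_B$ is null-homologous, $\Sigma'$ has degree $\pm1$ over each $\Sigma_i$.

Make $\Sigma'\to K_B$ transverse to the midpoints of the petals and arcs, and compress $\Sigma'$ along their preimages. The dual graph of these curves has first Betti number at least $\ell$. For each $i$, one of the resulting closed surfaces maps to $\Sigma_i$ with non-zero degree, and so has genus at least $g_i$. These numbers already add up to the genus of $\Sigma'$.

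Hence the graph has first Betti number $\ell$, there is one surface of genus $g_i$ and degree $\pm1$ over each $\Sigma_i$, and all the others are spheres. The maps to the $\Sigma_i$ are homotopic to homeomorphisms. Join these surfaces to the $\Sigma_i$ by products, and fill the spheres with balls.
\end{cproof}

Glue the manifolds $M_B$ along the two copies of $F$. We obtain a compact oriented $3$-manifold $M$ with $\partial M=\Sigma$ and a map $M\to K$ that is the identity on $\Sigma$. It has degree one, so it is onto on fundamental groups. It respects the two graphs of groups and is the identity on the edge group. By the normal form theorem, each map $\pi_1M_B\to B$ is onto. The group $B$ is finitely generated and residually finite, and hence Hopfian. So these maps are isomorphisms, and so is $\pi_1M\to A$.
\end{proof}

It remains to bound the number of closed splittings. This is the Kneser--Haken argument, in the form given to it by Dunwoody.

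\begin{pro}\label{pieces}
Let $G$ be an orientable almost coherent $\PD_3$ group with a minimal splitting $T$ over surface groups. Then each vertex group, with its incident edges, is the pair of a compact orientable $3$-manifold with incompressible boundary.
\end{pro}

\begin{proof}
A vertex group $A$ is finitely generated and has infinite index. It is one-ended, by the Mayer--Vietoris sequence with coefficients in $\Z G$. Its deep components correspond to the incident edges, by Lemma \ref{half}(4). So it forms an orientable $\PD_3$ pair by Proposition \ref{core}. It is locally indicable by Corollary \ref{indicable}.

If some vertex pair has a closed splitting, use it to refine $T$. The new edge group is not commensurable with any old one, for otherwise it would be commensurable with an incident one. So the number of commensurability classes of edge groups, counted up to conjugacy, increases. We show that this number is bounded.

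Fix a simplicial $2$-complex $Y$ with $H_1(Y)=0$ on which $G$ acts freely and cocompactly. The preimages of the midpoints of edges under an equivariant map $Y\to T$ form a pattern of tracks. Its dual tree maps to $T$. Each edge $e$ of $T$ lies on the axis of some element, and the axis of this element in the dual tree contains a track over $e$. So $G$ splits over the stabiliser of this track. By \cite{Str77} and the Mayer--Vietoris sequence, $G$ does not split over a free group. Hence this stabiliser has finite index in $G_e$. Parallel tracks have commensurable stabilisers, and the number of disjoint non-parallel tracks in $G\backslash Y$ is bounded \cite{Dun85}. This gives the bound.

After finitely many refinements, Theorem \ref{small} applies to every vertex pair. Isomorphisms of surface groups are induced by homeomorphisms, so the resulting manifolds can be glued along the new edges.
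\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $G_0$ be an orientable normal subgroup of finite index that splits. By Theorem \ref{surface}, it splits over a surface group. Gluing the manifolds of Proposition \ref{pieces} gives a closed $3$-manifold $M$ with $\pi_1M\cong G_0$. It is aspherical, since $G_0$ is infinite and $\pi_2M\cong H^1(G_0;\Z G_0)=0$. It is irreducible by the Poincar\'e conjecture, and so it is Haken. A torsion-free finite extension of the group of a closed orientable Haken manifold is the group of a closed aspherical $3$-manifold \cite{Zim82}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $G$ be the double of the pair. By Theorem \ref{coherent} and Corollary \ref{indicable}, $A$ is locally indicable. As in the proof of Theorem \ref{small}, $G$ is then locally indicable, and so almost coherent. Apply Proposition \ref{pieces} to the splitting of $G$ along the boundary.
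\end{proof}

\end{document}
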